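# NON-EXISTENCE OF CALABI–YAU SIXFOLDS AND OF CERTAIN HYPERSURFACES OVER $\mathbb Z$

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

If a smooth projective variety $X/\mathbb Q$ has good reduction everywhere, its étale cohomology affords Galois representations with very little ramification, and this restricts its Hodge numbers. Fontaine [Fo2] and Abrashkin [Ab] proved that $h^{p,q}(X)=0$ for $p\ne q$ and $p+q\le 3$, and Abrashkin reached $p+q=4$ under the generalized Riemann hypothesis. In particular, there is no Calabi–Yau variety of dimension at most 3 over $\mathbb Z$. See [BMP] for a recent account. It is also an open question whether a hypersurface of degree $d\ge3$ in $\mathbb P^{n-1}_{\mathbb Z}$, with $n\ge 3$, can be smooth over $\mathbb Z$. Building on the method of Mestre [Me], Chenevier [Ch] showed that the Hasse–Weil conjectures force $n(d-2)/d>555$.

The results of this note are unconditional. Define the *level* of $H^w(X)$ to be the largest $|p-q|$ with $p+q=w$ and $h^{p,q}\neq0$. We prove (Theorem 4.5) that a non-zero level is at least 6, and that if it equals 6, then the extreme Hodge number is at least 2. Hence **no Calabi–Yau variety over $\mathbb Q$ of positive dimension at most 6 has good reduction everywhere**. It also follows that no hypersurface of positive dimension in the range of Table 1 is smooth over $\mathbb Z$. For cubics, the method of Fontaine and Abrashkin, which applies up to level 3, first fails in dimension 10. We do not settle the question on hypersurfaces in general, nor the case of sixfolds with $h^{6,0}\ge2$.

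| Degree | 3 | 4 | 5 | 6, 7, 8 | $\ge 9$ |
|---|---|---|---|---|---|
| Dimension at most | 17 | 11 | 9 | 7 | 5 |

TABLE 1. Hypersurfaces that cannot be smooth over $\mathbb Z$

We work 2-adically. A crystalline representation with Hodge–Tate weights in $[0,r]$, for $r=5$ or $6$, has residual field of root discriminant less than $2^{3+r/4}$ if it is unramified outside 2. For $r=6$ this is $22.62\ldots$, beyond the limit $4\pi e^\gamma=22.38\ldots$ of Odlyzko's unconditional bounds. Our main local observation (Proposition 2.8) is that an invariant quadratic form lowers the bound for $r=6$ to the bound for $r=5$, provided the extreme weights are simple. The Galois image is then a pro-2 group. To finish, we show that the matrix coefficients of all such pro-2 representations span a space of dimension at most 19. Tate twists and their extensions take up too much of this space to leave room for anything else.

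Ramification bounds outside the Fontaine–Laffaille range were given by Caruso and Liu [CL] and, by means of Wach modules, by Čoupek [Co]. Our local argument is a form of Fontaine's approximation method [Fo1], phrased in terms of discs as in [AS]. As in [Fo1] and [BK], local information becomes global because there is only one prime over 2 in the relevant fields. Bounding the span of a Galois image by reducing it modulo a prime goes back to Faltings [Fa].

We fix some notation. Varieties are geometrically connected, and good reduction at $p$ means the existence of a smooth proper model over $\mathbb Z_p$. The cyclotomic character $\chi$ has Hodge–Tate weight 1. The phrase "unramified outside 2" allows ramification at infinity. Ramification groups are numbered as in [Se, Ch. IV]. A Galois extension with group $G$ has *breaks at most* $u_0$ if the upper ramification groups $G^u$ at the primes over 2 are trivial for all $u>u_0$.

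## 2. Local estimates

Let $K_\infty=\mathbb Q_2(\boldsymbol\mu_{2^\infty})$ and $\Gamma=\mathrm{Gal}(K_\infty/\mathbb Q_2)$, and write $\gamma_a$ for the element with $\chi(\gamma_a)=a$. If $u>3$, then $\chi(\Gamma^u)\subset1+16\mathbb Z_2$. The inverse Herbrand function of $K_\infty/\mathbb Q_2$ satisfies
$$\psi(u)=7+8(u-3)\qquad(3\le u\le 4).$$
The field of norms of $K_\infty$ is $E=\mathbb F_2((\pi))$, with $\gamma_a(\pi)=(1+\pi)^a-1$. Let $C$ be a completed algebraic closure of $E$, with valuation normalized by $v(\pi)=1$.

For $L/\mathbb Q_2$ finite Galois, let $E_L$ be the field of norms of $LK_\infty$, let $y$ be a uniformizer of $E_L$, and put $\mathcal G=\mathrm{Gal}(LK_\infty/\mathbb Q_2)$. By [Wi, §3.3], the group $\mathcal G$ acts on $E_L$, its subgroup $H=\mathrm{Gal}(LK_\infty/K_\infty)$ is $\mathrm{Gal}(E_L/E)$, and for $u>0$ we have
$$(2.1)\qquad \mathcal G^u\cap H=H^{\psi(u)},\qquad v_{E_L}(\sigma y/y-1)\ge\psi_{E_L/E}(\psi(u))\quad\text{for }\sigma\in\mathcal G^u .$$

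Extend $v$ to the Tate algebra $C\langle s\rangle$ as the Gauss valuation. If $k$ is a finite field of characteristic 2, extend $v$ to $k\otimes_{\mathbb F_2}C\langle s\rangle$, and to matrices over this ring, by taking the minimum over coordinates. Let $\varphi$ be the identity on $k$ and squaring on the second factor, so that $v(\varphi w)=2v(w)$.

**Lemma 2.2.** *Let $\sigma\in\mathcal G^u$ with $u>0$, and put $m=1+\psi(u)$. There is a continuous homomorphism $\iota:\mathcal O_{E_L}\to\mathcal O_C\langle s\rangle$ which specializes to the identity at $s=0$ and to $\sigma$ at $s=1$, and which satisfies $v(\iota f-f)\ge m$ for all $f\in\mathbb F_2[[\pi]]$.*

**Proof.** Write $\mathcal O_{E_L}=l[[y]]$ and $\pi=P(y)$. Let $\iota$ be the $l$-algebra map with $\iota(y)=y+s(\sigma y-y)$. By Weierstrass preparation, $P(Y)-\pi$ is a unit times $\prod_h(Y-hy)$, where $h$ runs over the inertia group of $E_L/E$. Hence
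$$v(\iota\pi-\pi)\ge\sum_h\min\{v(\sigma y-y),\,v(hy-y)\}\ge1+\psi(u),$$
by (2.1) and [Se, Ch. IV, §3, Lemma 3]. ∎

**Lemma 2.3.** *If $w\in k\otimes C\langle s\rangle$ and $v(\varphi w-w)>0$, then $v(w(1)-w(0))>0$.*

**Proof.** We have $v(w)\ge0$, since otherwise $v(\varphi w-w)=2v(w)<0$. Each coordinate of $w$ therefore reduces to an idempotent of $\bar{\mathbb F}_2[s]$, which is a constant. ∎

Let $\mathcal O$ be the ring of integers in a finite extension of $\mathbb Q_2$, with residue field $k$. Let $T$ be a stable $\mathcal O$-lattice of rank $d$ in a crystalline representation of $G_{\mathbb Q_2}$, and put $\xi=2+\pi$. We recall the theory of Wach modules [Be, §§II.1, III.4]. The $(\varphi,\Gamma)$-module of $T$ is spanned by a unique free $\Gamma$-stable $\mathcal O[[\pi]]$-submodule $N$ of rank $d$ such that $\Gamma$ acts trivially on $N/\pi N$ and $\varphi^*N[1/\xi]=N[1/\xi]$. For a basis $\mathbf n$, written as a column, define matrices $A$ and $G_\gamma$ by
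$$\mathbf n=A\varphi(\mathbf n),\qquad \gamma\mathbf n=G_\gamma\mathbf n .$$
If the weights lie in $[a,b]$, then $\xi^{-a}A$ and $\xi^bA^{-1}$ have entries in $\mathcal O[[\pi]]$. By uniqueness, the construction commutes with duals, tensor products and exterior powers. The Wach module of $\mathcal O(j)$ is $\pi^{-j}\mathcal O[[\pi]](j)$.

Put $\bar T=T\otimes k$ and $\bar N=N\otimes k$. We keep the names $A$ and $G_\gamma$ for the reduced matrices. Note that $\xi$ reduces to $\pi$.

**Lemma 2.4.** *For $j\ge 0$, we have $(\gamma_{-1}-1)\pi^j\bar N\subset\pi^{j+1}\bar N$ and $(\gamma_5-1)\pi^j\bar N\subset\pi^{j+2}\bar N$. If $\gamma\in\Gamma^u$ with $u>3$, then $v(G_\gamma-1)\ge8$.*

**Proof.** The first inclusion is clear. Before reduction, write $G_{\gamma_a}\equiv1+\pi B_a \pmod{\pi^2}$. Since $\Gamma$ is commutative, the cocycle relation gives $(a-1)B_b=(b-1)B_a$. Thus $B_5=-2B_{-1}$ vanishes over $k$. As $\gamma_5\pi\equiv\pi \pmod{2,\pi^4}$, the second inclusion follows. Finally, $\gamma_5^4-1=(\gamma_5-1)^4$ on $\bar N$, and $5^4$ generates $1+16\mathbb Z_2$. ∎

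Suppose the weights lie in $[0,r]$, and choose $L$ so that $G_L$ acts trivially on $\bar T$. Then $\bar T\otimes E_L=\bar N\otimes E_L$, so each $t\in\bar T$ can be written as $t=x(t)\mathbf n$ with a row vector $x(t)$ over $k\otimes E_L$. We have
$$(2.5)\qquad \varphi(x(t))=x(t)A,\qquad x(\sigma t)=\sigma(x(t))\,G_\sigma\quad(\sigma\in\mathcal G).$$
Let $U$ be the matrix whose rows are the $x(t)$ for $t$ in a basis of $\bar T$. Then $x(t)U^{-1}\in k^d$ is the coordinate vector of $t$. Since $A$ and $\pi^rA^{-1}$ are integral, (2.5) gives $v(x)\le2v(x)\le v(x)+r$. Likewise $Y=\pi^rU^{-1}$ satisfies $\varphi(Y)=\pi^rA^{-1}Y$. Therefore
$$(2.6)\qquad 0\le v(x(t))\le r\quad\text{for }t\ne0,\qquad v(U^{-1})\ge-r .$$

**Proposition 2.7.** *Let $r=5$ or $6$. If the weights of $T$ lie in $[0,r]$, then the field cut out by $\bar T$ has breaks at most $2+r/4$.*

**Proof.** Let $\sigma\in\mathcal G^u$ with $u>2+r/4$, and take $\iota$ and $m$ as in Lemma 2.2. Then $m>2r$. For $x=x(t)$, put $w=\iota(x)U^{-1}$. From $\varphi(U)=UA$ we obtain
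$$\varphi w-w=\iota(x)\,(\iota A-A)\,\varphi(U)^{-1},$$
which has valuation at least $m-2r>0$. By Lemma 2.3, $w(0)$ and $w(1)$ agree modulo the maximal ideal. Now $w(0)$ is the coordinate vector of $t$. By (2.5) and Lemma 2.4, $w(1)$ differs from the coordinate vector of $\sigma t$ by a vector of valuation at least $8-r>0$. Hence $\sigma t=t$. ∎

**Proposition 2.8.** *Suppose the weights of $T$ lie in $[0,6]$, and the weight 0 has multiplicity one. Assume there is a perfect symmetric equivariant pairing $T\times T\to\mathcal O(6)$ with $\langle t,t\rangle\in2\mathcal O(6)$ for all $t$. Then the field cut out by $\bar T$ has breaks at most $13/4$.*

**Proof.** The pairing induces a perfect pairing on $N$ with values in $\pi^{-6}\mathcal O[[\pi]](6)$. This pairing is even, because divisibility by 2 can be tested over the period ring in which $N$ and $T$ become isomorphic. Thus $\bar N$ carries a quadratic form $\pi^{-6}Q$ with $Q$ non-singular. After enlarging $\mathcal O$, Hensel's lemma lets us choose $\mathbf n$ so that $Q$ is the standard split form. Write $(\ ,\ )$ for its polar form. Then
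$$\langle t,t'\rangle=\pi^{-6}(x(t),x(t')),\qquad Q(xA)=\pi^6Q(x).$$
The Cartan decomposition of the orthogonal matrix $\pi^{-3}A$ gives $A=g_1Dg_2$, where $g_1,g_2$ are isometries of $Q$ over $k[[\pi]]$ and $D$ is diagonal with powers of $\pi$ as entries. The weights of $\wedge^2T$ are at least 1, so $v(\wedge^2A)\ge1$.

Let $\sigma\in\mathcal G^u$ with $u>13/4$, and take $\iota$ and $m$ as in Lemma 2.2. Then $m>10$. Fix $t,t'\in\bar T$, and put
$$\tilde x=\iota(x(t)),\qquad x'=x(t'),\qquad z=(\tilde x,x'),\qquad \omega=\tilde x\wedge x'.$$
Since $\varphi(\tilde x)=\tilde x\,\iota(A)$, we have $v(\varphi\omega-\omega\cdot\wedge^2A)\ge m$. Hence $2v(\omega)\ge\min\{v(\omega)+1,m\}$, so $v(\omega)\ge1$ and
$$(2.9)\qquad v(\varphi\tilde x\wedge\varphi x')\ge2 .$$

Define $x^*=\tilde x\,\iota(g_1)\,\iota(D)D^{-1}g_1^{-1}$ and $1+\Theta=\iota(g_2)^{-1}g_2$. Then
$$v(x^*-\tilde x)\ge m-1,\qquad v(\Theta)\ge m,\qquad x^*A=\varphi(\tilde x)(1+\Theta).$$
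Pairing the last equation with $x'A=\varphi(x')$ gives
$$(2.10)\qquad \pi^6(x^*,x')=\varphi(z)+(\varphi(\tilde x)\Theta,\varphi(x')).$$
Because $1+\Theta$ preserves $Q$, we have $(e\Theta,e)=Q(e\Theta)$ for every vector $e$. The bilinear form $(e\Theta,e')$, whose coefficients have valuation at least $m$, is therefore alternating up to terms of valuation at least $2m$. By (2.9), the last term of (2.10) has valuation at least $m+2$. It follows that
$$v(\varphi z-\pi^6z)\ge m+2>12 .$$

Lemma 2.3 now applies to $w=\pi^{-6}z$. We have $w(0)=\langle t,t'\rangle$, while $v(w(1)-\langle\sigma t,t'\rangle)\ge2$ by Lemma 2.4. Hence $\langle\sigma t,t'\rangle=\langle t,t'\rangle$ for all $t'$, and $\sigma t=t$. ∎

## 3. Controlling the residual fields

Let $\zeta$ be a primitive 16th root of unity, $F=\mathbb Q(\zeta)$ and $\lambda=1-\zeta$. The field $F$ has class number 1. Its breaks over $\mathbb Q$ are at most 3, and $\psi_{F/\mathbb Q}(u)=7+8(u-3)$ for $u\ge3$. In particular, $u=13/4$ and $u=7/2$ correspond to 9 and 11 in the upper numbering over $F$. Let $M_0$ and $M_1$ be the ray class fields of $F$ modulo $\lambda^{12}$ and $\lambda^{10}$ respectively. Both are Galois over $\mathbb Q$. The goal of this section is the following proposition.

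**Proposition 3.1.** *Let $L/\mathbb Q$ be a finite Galois extension unramified outside 2.*

(i) *If $[L:\mathbb Q]$ is a power of 2 and $L$ has breaks at most $7/2$, then $L\subset M_0$.*

(ii) *If $L$ has breaks at most $13/4$, then $L\subset M_1$.*

The first ingredient is a computation in class field theory.

**Lemma 3.2.** *We have $\mathrm{Gal}(M_0/F)=\langle\sigma\rangle\times\langle\tau\rangle$, with $\sigma$ of order 4 and $\tau$ of order 2. The distinct non-trivial ramification groups are*
$$\langle\sigma,\tau\rangle\supset\langle\sigma^2,\tau\rangle\supset\langle\sigma^2\rangle,$$
*with upper breaks $5,9,11$ and lower breaks $5,13,21$. The field $M_1$ is the fixed field of $\sigma^2$.*

**Proof.** Let $U^j=1+\lambda^j\mathbb Z_2[\zeta]$, and say that an element of $U^j\setminus U^{j+1}$ has depth $j$. The Galois group is the quotient of $U^1/U^{12}$ by the global units, and its upper filtration is the image of the $U^j$. Put $\eta=\zeta+\zeta^{-1}=2+\zeta^{-1}\lambda^2$, and consider the cyclotomic units
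$$\epsilon_1=\zeta,\qquad \epsilon_2=\zeta(1+\zeta+\zeta^2),\qquad \epsilon_3=\frac{\zeta^4\epsilon_2}{1+\zeta+\zeta^2+\zeta^3+\zeta^4},\qquad \epsilon_4=\frac{1-\eta}{1+\eta}.$$
Modulo $(2)=(\lambda^8)$, we have $1+\zeta+\zeta^2\equiv1+\lambda+\lambda^2$ and $1+\dots+\zeta^4\equiv1+\lambda^3+\lambda^4$. Hence $\epsilon_2\equiv1+\lambda^3$ and $\epsilon_3\equiv1+\lambda^7$. Since $2\equiv\lambda^8\pmod{\lambda^{12}}$, we also have
$$(3.3)\qquad\epsilon_4\equiv1+2\eta\equiv1+\lambda^{10}+\lambda^{11}\equiv(1+\lambda^5)^2(1+\lambda^{11})\pmod{\lambda^{12}}.$$
Up to local squares, the $\epsilon_i$ have the distinct odd depths $1,3,7,11$, all less than 16. So they are independent modulo squares, and they generate a subgroup of odd index in the unit group of $F$.

In $U^1/U^{12}$, the $\epsilon_i$ have orders $16,4,2,2$, so they generate a group of order at most $2^8$. Their powers have the eight depths $1,2,4,8,3,6,7,10$. The order is thus exactly $2^8$, and the quotient has order 8, with breaks at the missing depths $5,9,11$. Let $\sigma$ and $\tau$ be the classes of $1+\lambda^5$ and $1+\lambda^9$. Then $\tau^2=1$, and $\sigma^2$ is the class of $1+\lambda^{11}$ by (3.3). The lower breaks are $5$, $5+2\cdot4$ and $13+4\cdot2$. ∎

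**Proof of Proposition 3.1**(i). Let $H=\mathrm{Gal}(LM_0/F)$. This is a 2-group with breaks at most 11, so its abelianization is $\mathrm{Gal}(M_0/F)$. An inertia group over $\lambda$ maps onto the abelianization, and hence equals $H$. We may therefore view $H$ as a Galois group of local fields. Lift $\sigma$ and $\tau$ to generators of $H$, with $\tau\in H^9$.

Suppose $H$ is not abelian. Passing to a quotient, we may assume that $[H,H]$ has order 2. It is then central and generated by $[\sigma,\tau]$. The subgroup $H'=\langle\sigma^2,\tau,[\sigma,\tau]\rangle$ is abelian of index 2, and its fixed field $F'$ has break 5 over $F$. As $\psi_{F'/F}(u)=2u-5$ for $u\geq 5$, we find $\tau\in H'^{\,13}$ and $H'^{\,18}=1$. By local class field theory, $\tau$ is the symbol of a unit $\epsilon\in U_{F'}^{13}$. Then $[\sigma,\tau]$ is the symbol of $\sigma(\epsilon)/\epsilon\in U_{F'}^{18}$, so it is trivial. This contradiction shows that $H$ is abelian and $L\subset M_0$. ∎

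The second ingredient is Odlyzko's bound, in the form given by Poitou [Po]. For a totally imaginary field $K$ of degree $n$,
$$(3.4)\qquad \tfrac1n\log|d_K|\ \ge\ \gamma+\log4\pi-6.8605\,n^{-2/3},\qquad \gamma+\log 4\pi=3.1082\ldots$$

**Proof of Proposition 3.1**(ii). By Lemma 3.2, the field $M_1$ has degree 32 and breaks at most $13/4$, so we may assume $L\supset M_1$. The 2-adic valuation of the different of $L$ is $\int_{-1}^\infty(1-|G^u|^{-1})\,du<17/4$, where $G=\mathrm{Gal}(L/\mathbb Q)$. Then (3.4) gives $[L:\mathbb Q]\le275$. Hence $\mathrm{Gal}(L/M_1)$ has order at most 8. If it is not trivial, it has a quotient of prime order $\ell$.

Suppose $\ell=2$. The compositum of the quadratic extensions of $M_1$ inside $L$ is a Galois 2-extension of $\mathbb Q$. By (i) it equals $M_0$. But $M_0$ has a break at $7/2$, a contradiction.

Suppose $\ell$ is odd. The only prime over 2 in $M_1$ has residue field $\mathbb F_2$, so the corresponding cyclic extension of $M_1$ is everywhere unramified. Its degree over $\mathbb Q$ is at least 96. Its root discriminant is that of $M_1$, namely $2^{3+26/32}$ by Lemma 3.2. For this root discriminant, (3.4) bounds the degree by 56, again a contradiction. ∎

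## 4. Non-existence results

Let $G$ now be the Galois group of the maximal pro-2 extension of $\mathbb Q$ unramified outside 2. Its Frattini quotient is $\mathrm{Gal}(\mathbb Q(\boldsymbol\mu_8)/\mathbb Q)$. Hence $G_{\mathbb Q_2}$ maps onto $G$, and $G$ is topologically generated by a complex conjugation and one other element. Denote by $\mathcal C$ the category of $\mathbb Q_2$-representations of $G$ that are crystalline at 2 with weights in $[0,6]$.

**Proposition 4.1.** *If $V$ is in $\mathcal C$, the image of $\mathbb Q_2[G]$ in $\mathrm{End}(V)$ has dimension at most 19.*

**Proof.** This dimension is that of the space $W$ of functions on $G$ spanned by the matrix coefficients of $V$. Under right translation, $W$ is a quotient of a sum of copies of $V$, so it lies in $\mathcal C$. Let $T\subset W$ be the lattice of $\mathbb Z_2$-valued functions. Then $\bar T=T/2T$ is a space of continuous $\mathbb F_2$-valued functions on $G$, and we must show $\dim\bar T\le19$.

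By Propositions 2.7 and 3.1(i), the field cut out by $\bar T$ lies in $M_0$. We use the notation of §2, with $r=6$, $k=\mathbb F_2$ and $L$ the completion of $M_0$. The breaks of $K_\infty$ over $\mathbb Q_2(\zeta)$ are at least 15, while those of $L$ are at most 11. So for $u\le15$, the $u$-th ramification group of $LK_\infty/\mathbb Q_2(\zeta)$ is $\mathrm{Gal}(M_0/F)^u\times\mathrm{Gal}(K_\infty/\mathbb Q_2(\zeta))$. By (2.1), $H=\mathrm{Gal}(E_L/E)$ is therefore the group of Lemma 3.2, with the same filtration. The different of $E_L/E$ has exponent $4\cdot6+2\cdot14+22=74$.

Put $a=\sigma-1$ and $b=\tau-1$, so that $\mathbb F_2[H]=\mathbb F_2[a,b]/(a^4,b^2)$, and let $\mathfrak a=(a,b)$. On $E_L$, the operators $a$, $b$ and $a^2=\sigma^2-1$ raise $v_{E_L}=8v$ by at least $5$, $13$ and $21$ respectively. Equality holds on elements of odd valuation.

*Step 1: the invariants of $H$.* For $0\le j\le 6$, let $S_j=\{t\in\bar T^H: v(x(t))\ge j\}$, a subspace of $\pi^j\bar N$. By Lemma 2.4 and (2.6), $S_j$ is killed by $(\gamma_{-1}-1)^e(\gamma_5-1)^f$ whenever $e+2f>6-j$. Since $G_{\mathbb Q_2}$ maps onto $G$, the elements of $\bar T^H$ are functions on $\Gamma$. Such a function is determined by the values at the identity of its images under these operators, for $e\in\{0,1\}$ and $f\ge0$. Hence
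$$\dim S_j\le7-j .$$

*Step 2: the action of $H$.* A matrix coefficient of $H$ on $\bar T$ has the form $c(h)=\pi^{-6}\sum_ih(x_i)y_i$, where $x_i,y_i\in\mathcal O_{E_L}$ by (2.6). Put $\theta_c=\sum_hc(h)h\in\mathbb F_2[H]$, and choose $z\in E_L$ with $v_{E_L}(z)=-73$. As $z$ lies in the inverse different,
$$\theta_c(z)=\pi^{-6}\sum_i\mathrm{Tr}_{E_L/E}(x_iz)\,y_i$$
satisfies $v_{E_L}(\theta_cz)\ge-48$. On the other hand, $z$, $az$, $bz$ and $a^2z$ have valuations $-73$, $-68$, $-60$ and $-52$, and every element of $\mathfrak a^2z$ has valuation at least $-55$. So the span of the $\theta_c$ lies in the 5-dimensional space $\mathfrak a^2$ and does not contain $a^2$.

It follows that the image of $\mathbb F_2[H]$ in $\mathrm{End}(\bar T)$ has dimension at most 4. Since $\mathfrak a^5=0$, it also follows that $\mathfrak a^3$ kills every matrix coefficient, and hence kills $\bar T$. There is thus a linear relation among the images of $a,b,a^2,ab$. Multiplying it by $a$ if necessary, we get a relation between the images of $a^2$ and $ab$. So the image of $\mathfrak a^2$ is spanned by one element $\beta\in\{a^2,ab\}$.

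*Step 3: the count.* For $t\in\bar T$, the vector $x(\beta t)$ has entries in $E$ and valuation at least $\min\{22,14+5\}/8>2$. Hence $\beta\bar T\subset S_3$.

If $\beta t=0$, then $\sigma^2$ fixes $t$. So $x(t)$ is integral over the quartic extension of $E$ fixed by $\sigma^2$ and has entries in that field, whose lower breaks are 5 and 13. The vectors $x(at)$ and $x(bt)$ then have entries in $E$ and valuations at least $6/4$ and $14/4$. Thus $(a,b)$ maps $\ker\beta$ to $S_2\oplus S_4$, with kernel $S_0$. By Step 1,
$$\dim\bar T\le\dim S_3+\dim S_2+\dim S_4+\dim S_0\le4+5+3+7=19. \qquad∎$$

**Proposition 4.2.** *Every irreducible object of $\mathcal C$ is $\mathbb Q_2(i)$ for some $i$.*

**Proof.** Let $V$ be irreducible, and let $V_1$ be a constituent of $V\otimes\bar{\mathbb Q}_2$, of dimension $d$. If $d=1$, then $V_1$ is a power of $\chi$ times a character unramified at all finite primes, and we are done. Suppose $d\ge2$, and let $\nu\ge1$ be the number of Tate twists of $V$ that lie in $\mathcal C$.

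For $n=3$ and $5$, the global Euler characteristic formula gives a non-split extension of $\mathbb Q_2$ by $\mathbb Q_2(n)$, unramified outside 2. It has pro-2 image and is crystalline [BlK, Ex. 3.9]. Twisting, we obtain six non-split extensions in $\mathcal C$, one of $\mathbb Q_2(i)$ by $\mathbb Q_2(j)$ for each pair $0\le i<j\le6$ with $j-i\in\{3,5\}$.

Apply Proposition 4.1 to the sum of these six extensions and the $\nu$ twists of $V$. The radical of the image algebra has dimension at least 6, because the six pairs are distinct. Its semisimple quotient has dimension at least $7+\nu d^2$. Hence $\nu d^2\le6$, so $d=2$ and $\nu=1$. The weights of $V_1$ are then $0$ and $6$, and $\det V_1=\chi^6$. Complex conjugation has determinant 1, so it acts as a scalar. As $G$ needs only one further generator, $V_1$ is reducible, a contradiction. ∎

To use Proposition 2.8, we need a suitable lattice. The following argument is a well-known device; compare [La, Lemma 2.4].

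**Lemma 4.3.** *Let a compact group act continuously by isometries on a non-degenerate quadratic space $(V,Q)$ of even dimension at least 6 over a 2-adic field. After a finite extension of scalars, there is a stable lattice on which $Q$ is integral and its polar form is perfect.*

**Proof.** We may assume $Q$ is split. By [BT], the building of $\mathrm{SO}(V)$ is the set of additive norms
$$\alpha\Big(\sum a_ie_i+b_if_i\Big)=\min_i\{v_2(a_i)+c_i,\ v_2(b_i)-c_i\},$$
where $(e_i,f_i)$ is a hyperbolic basis and $c_i\in\mathbb R$. A compact subgroup of $\mathrm O(V)$ fixes a point of the building. It then fixes the barycenter of the facet containing that point, for which the $c_i$ are rational. Over an extension whose value group contains the $c_i$, the stable lattice $\{\alpha\ge0\}$ is spanned by a hyperbolic basis. ∎

**Theorem 4.4.** *Let $V$ be a $\mathbb Q_2$-representation of $G_{\mathbb Q}$, unramified outside 2 and crystalline at 2. Assume one of the following.*

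(i) *The weights lie in $[0,5]$.*

(ii) *The weights lie in $[0,6]$, the weight 0 has multiplicity one, and there is a non-degenerate symmetric equivariant pairing $V\times V\to\mathbb Q_2(6)$.*

*Then every composition factor of $V$ has the form $\mathbb Q_2(i)$.*

**Proof.** In case (i), let $T$ be any stable lattice. In case (ii), add copies of $\mathbb Q_2(3)$ to make the dimension even and at least 6. Then Lemma 4.3, applied to $V(-3)$ with $Q(t)=\frac12\langle t,t\rangle$, provides a stable $\mathcal O$-lattice $T$ as in Proposition 2.8. By Proposition 2.7 or 2.8, the field cut out by $\bar T$ has breaks at most $13/4$. By Proposition 3.1(ii), it lies in $M_1$. Hence the image of $G_{\mathbb Q}$ is a pro-2 group, $V$ is in $\mathcal C$, and Proposition 4.2 applies. ∎

**Theorem 4.5.** *Let $X/\mathbb Q$ be a smooth projective variety with good reduction everywhere. Suppose $H^w(X)$ has level at most 6, and $h^{p,q}(X)\le1$ whenever $p+q=w$ and $|p-q|=6$. Then $h^{p,q}(X)=0$ for all $p\ne q$ with $p+q=w$.*

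**Proof.** By duality we may assume $w\le\dim X$. The dual $V$ of $H^w(X_{\bar{\mathbb Q}},\mathbb Q_2)$ is unramified outside 2. It is crystalline at 2, and the weight $p$ has multiplicity $h^{p,w-p}$ [Ts]. If the level is at most 5, a twist of $V$ satisfies condition (i) of Theorem 4.4. If the level is 6, then $w$ is even, and the hard Lefschetz theorem gives a non-degenerate symmetric pairing $V\times V\to\mathbb Q_2(w)$. So $V(3-w/2)$ satisfies condition (ii). In either case the composition factors of $V$ are of the form $\mathbb Q_2(i)$, and the Weil conjectures force $2i=w$. ∎

**Corollary 4.6.** *No smooth projective variety over $\mathbb Q$ with $h^{6,0}=1$ has good reduction everywhere. Neither does any smooth projective variety of dimension $n$, with $1\le n\le6$, whose canonical bundle is trivial.*

**Proof.** Apply Theorem 4.5 with $w=6$ or $w=n$. ∎

As a second application, we treat hypersurfaces.

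**Corollary 4.7.** *Let $n,d\ge3$, and suppose a hypersurface of degree $d$ in $\mathbb P^{n-1}_{\mathbb Z}$ is smooth over $\mathbb Z$. Then $n-2\lceil n/d\rceil\ge6$, and the inequality is strict if $d$ divides $n$. In particular, $n(d-2)/d>6$, and the hypersurface is outside the range of Table 1.*

**Proof.** By Griffiths' description (see [Ch, §2.1]), the primitive Hodge number $h^{p,n-2-p}$ is the number of ways to write $(p+1)d$ as an ordered sum of $n$ integers in $[1,d-1]$. It is first non-zero for $p+1=\lceil n/d\rceil$. So $H^{n-2}$ has level $n-2\lceil n/d\rceil$, and the extreme Hodge number is 1 if $d$ divides $n$. The level is positive unless $(n,d)=(4,3)$. Apart from this case, the assertion follows from Theorem 4.5.

The case of cubic surfaces is well known. By Minkowski's theorem, the 27 lines would be defined over $\mathbb Z$, and so over $\mathbb F_2$. Each line meets ten others, and at most three lines pass through a point. A line would then have at least five points over $\mathbb F_2$, which is impossible. ∎

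When the extreme Hodge number in level 6 is at least 2, the estimate (2.9) is no longer available. We are then left with the bound $2^{9/2}$ of Proposition 2.7, for which (3.4) says nothing.
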